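\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Analytic Pseudo-Rotations]{Analytic Ergodic Pseudo-Rotations of the
Disc with Prescribed Rotation Number and an Application to Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irrational number $\alpha$ is the rotation number of an
ergodic real analytic pseudo-rotation of the disc as soon as its continued
fraction denominators satisfy $\limsup \ln q_{n+1}/(q_n\ln q_n)=\infty$.
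This answers a question of Fayad and Krikorian for an explicit class of
numbers, though not for all non-Brjuno numbers. Together with R\"ussmann's
theorem, it determines the critical exponent for the stability of elliptic
fixed points of analytic area preserving maps: if
$q_{n+1}\approx\exp(q_n^s)$, they are always stable for $s<1$ and can be
unstable for $s>1$. We also show that Birkhoff's rigidity conjecture fails
at every $\alpha$ with $\limsup\ln q_{n+1}/q_n=\infty$. The proofs rest on
gluing two complex shears into one real, almost symplectic map.
\end{abstract}

\maketitle

\section{Motivations and main results}

Let $\D\subset\R^2$ be the closed unit disc, $\mu$ its normalized area, and
$R_t$ the rotation of angle $2\pi t$. A \emph{pseudo-rotation} is an
orientation and area preserving diffeomorphism $f$ of $\D$ which fixes $0$
and has no other periodic point. Its rotation number is $\alpha$ if $Df(0)$
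is conjugate to $R_\alpha$ in $SL(2,\R)$. We call $f$ \emph{analytic} if it
extends real analytically to a neighborhood of $\D$.

Let $p_n/q_n$ be the convergents of $\alpha\in\R\setminus\Q$. Recall that
$\alpha$ is a \emph{Brjuno number} if $\sum\ln q_{n+1}/q_n<\infty$. In their
ICM 2018 paper, Fayad and Krikorian asked whether analytic ergodic
pseudo-rotations exist and, if so, whether their rotation number can be any
non-Brjuno number \cite[Question 5]{FK18}. The first part has since been
answered. This paper is about the second.

\subsection{Review of earlier results}

\subsubsection{Smooth pseudo-rotations.}
Anosov and Katok \cite{AK} built ergodic $C^\infty$ pseudo-rotations as
limits of conjugates of rotations. Fayad and Saprykina \cite{FS} realized
every Liouville rotation number in this way. Diophantine numbers are
excluded by Herman's last geometric theorem \cite{FK09}.

\subsubsection{Analytic pseudo-rotations.}
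R\"ussmann \cite{R} proved that an elliptic fixed point of an analytic area
preserving map is Lyapunov stable if its rotation number is a Brjuno number.
A conjecture attributed to Birkhoff predicted that every analytic
pseudo-rotation is analytically conjugate to a rotation
\cite[Question 4]{FK18}. Berger disproved it by constructing transitive
examples \cite{B2}, after treating the cylinder \cite{B1}. Delaporte
\cite{D1,D2} then obtained ergodic and minimally ergodic examples.

\subsubsection{Comparison of the smooth case and the analytic case.}
In \cite{B2,D1,D2} the rotation number is an output of the construction:
each rational approximation is chosen after the previous conjugacy is known.
To our knowledge, no explicit number was known to be the rotation number of
a non-linearizable analytic pseudo-rotation of the disc. To prescribe
$\alpha$ one must control, in terms of $q$, conjugacies which commute with
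$R_{1/q}$. In the smooth case rescaling gives polynomial bounds. In the
analytic case the bounds are needed on large complex domains, and there each
further composition of twist maps costs another exponential.

\subsection{Realization theorems.}
Our main result needs only one exponential.

\begin{Theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ satisfy
\begin{equation}\label{arith}
\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n\ln q_n}=\infty .
\end{equation}
Then there is an analytic pseudo-rotation of $\D$ with rotation number
$\alpha$ which is ergodic for $\mu$.
\end{Theorem}

For instance, \eqref{arith} holds if the partial quotients are
$a_{n+1}=2^{q_n^2}$. For non-linearizability, the factor $\ln q_n$ can be
removed. What remains is Cremer's classical condition for holomorphic germs
in one variable.

\begin{Theorem}\label{cremer}
Let $\alpha\in\R\setminus\Q$ satisfy $\limsup\ln q_{n+1}/q_n=\infty$. Then
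there is an analytic pseudo-rotation of $\D$ with rotation number $\alpha$
which is $C^\infty$ conjugate to $R_\alpha$, but not analytically conjugate
to it, even on the open disc.
\end{Theorem}

\begin{Remark}
These theorems do not cover all non-Brjuno numbers. We leave the question of
\cite{FK18} open for the non-Brjuno numbers with
$\ln q_{n+1}=O(q_n\ln q_n)$. The next corollary shows that the power of
$q_n$ in \eqref{arith} cannot be lowered.
\end{Remark}

\subsection{Application: stability of elliptic fixed points.}
Set
$$s(\alpha)=\limsup_{n\to\infty}\frac{\ln\ln q_{n+1}}{\ln q_n}.$$

\begin{Corollary}
Let $\alpha\in\R\setminus\Q$.
\begin{enumerate}
\item If $s(\alpha)<1$, every elliptic fixed point with rotation number
$\alpha$ of an analytic area preserving map is Lyapunov stable, and no
analytic pseudo-rotation with rotation number $\alpha$ is ergodic.
\item If $s(\alpha)>1$, both statements fail.
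\end{enumerate}
\end{Corollary}

Indeed, a stable fixed point has small invariant neighborhoods, which
excludes ergodicity. If $s(\alpha)<1$ then $\alpha$ is a Brjuno number, so
(1) is R\"ussmann's theorem. Part (2) follows from Theorem \ref{main}.

\subsection{A gluing theorem.}
We complexify the plane with the coordinates $\xi=x+iy$, $\eta=x-iy$, and put
$$I=\xi\eta,\qquad \Omega=d\xi\wedge d\eta,\qquad
\sigma(\xi,\eta)=(\bar\eta,\bar\xi),\qquad D_R=\{|\xi|,|\eta|<R\}.$$
The real plane is the fixed set of $\sigma$, and
$R_t(\xi,\eta)=(e^{2\pi it}\xi,e^{-2\pi it}\eta)$. A $C^\infty$ map
$h:D_R\to\C^2$ is \emph{admissible} if it commutes with $\sigma$ and is the
identity near $0$, near the curve $\{I=1\}$, and at the real points with
$I\ge1$. It need not be holomorphic or injective.

\begin{Theorem}\label{glue}
Let $0<\kappa\le1/20$, $R\ge2$ and $k\ge1$. There are $C>0$ and, for every
large $q$, an admissible map $h:D_R\to\C^2$ commuting with $R_{1/q}$ such
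that:
\begin{enumerate}
\item $\|h^*\Omega-\Omega\|_{C^k(D_R)}\to0$ as $q\to\infty$;
\item $\|I\circ h\|_{C^{k+1}(D_R)}\le e^{Cq\ln q}$;
\item for all bounded Borel functions $u,v$ on $\R$,
$$\inf_{t\in\R}\int_{6\kappa}^{1-6\kappa}|u-t|^2\,dI\le
C_\kappa\int_\D|u\circ I-v\circ I\circ h|^2\,d\mu,$$
where $C_\kappa$ depends only on $\kappa$.
\end{enumerate}
\end{Theorem}

The idea is as follows. A shear $I\mapsto I+\zeta_+$, with
$\zeta_+=\xi^q\cdot(\text{a function of }I)$, extends to a symplectic map,
but this map is not real. We use it where $|\zeta_+|\gg|\zeta_-|$, and use
its mirror image $I\mapsto I+\zeta_-$ where $|\zeta_-|\gg|\zeta_+|$. The two
are joined by an exact model, found by splitting a Fourier series into
positive and negative modes. Only $I\circ h$ has to be estimated, so Runge's
theorem can be used freely in the angle variable.

Theorem \ref{main} then follows from the scheme of \cite{AK}. The idea of
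allowing non-holomorphic conjugacies, and recovering analyticity at the end
from the Newlander--Nirenberg theorem, is due to Berger \cite{B2}.

\medskip
\noindent\textit{Outline of the paper.} Section 2 contains preliminaries.
Theorem \ref{glue} is proved in Section 3, Theorem \ref{main} in Section 4,
and Theorem \ref{cremer} in Section 5.

\section{Preliminaries}

\subsection{Notation}
Of the continued fraction expansion we only use
$|\alpha-p_n/q_n|\le1/q_{n+1}$. For a function of one complex variable we
write $\phi^*(I)=\overline{\phi(\bar I)}$. Where $\xi\ne0$ we have
$\Omega=d\ln\xi\wedge dI$.

If an admissible map is a local diffeomorphism, its restriction to the real
points extends by the identity to a proper local diffeomorphism of $\R^2$.
This extension is a diffeomorphism of $\R^2$, and it preserves $\D$.

\subsection{Complex structures defined by a two-form}

\begin{Lemma}\label{straight}
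Let $\Omega'$ be a smooth closed complex two-form on $D_3$ such that
$\Omega'\wedge\Omega'=0$, $\Omega'\wedge\overline{\Omega'}$ vanishes nowhere,
$\sigma^*\Omega'=-\overline{\Omega'}$, and the pull-back of $\Omega'$ to
$\{I=1\}$ is zero. Let $f:D_2\to D_3$ be a smooth map which commutes with
$\sigma$, satisfies $f^*\Omega'=\Omega'$, and restricts to a diffeomorphism
of $\D$ fixing $0$. Then:
\begin{enumerate}
\item $D_3$ has a complex structure for which $f$ is holomorphic and the
real plane is a totally real analytic surface;
\item there is an orientation preserving diffeomorphism $\Psi$ of $\D$ fixing
$0$, analytic up to the boundary from this structure to the standard one,
which sends $\Omega'|_\D$ to a constant multiple of $dx\wedge dy$.
\end{enumerate}
In particular $\Psi f\Psi^{-1}$ is analytic and area preserving.
\end{Lemma}

\begin{proof}
The kernel of $\Omega'$ in the complexified tangent bundle has rank two and
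is transverse to its conjugate. It is involutive because $d\Omega'=0$. By the
Newlander--Nirenberg theorem \cite{NN} it is the bundle $T^{0,1}$ of a
complex structure. For this structure $\Omega'$ and $f$ are holomorphic and
$\sigma$ is antiholomorphic. This gives (1).

Two tangent vectors on which $\Omega'$ vanishes are complex dependent. Hence
$\{I=1\}$ is a $\sigma$-invariant complex curve, and $\partial\D$ is an
analytic curve. By Grauert's embedding theorem \cite{G} the real surface has
an analytic Riemannian metric, and so has analytic isothermal coordinates.
The Riemann map of the interior of $\D$ extends analytically across
$\partial\D$ by reflection. We may therefore assume that the analytic
structure is standard, and that $\Omega'|_\D$ is a constant multiple of
$\varrho\,dx\wedge dy$, where $\varrho>0$ is analytic near $\D$ with mean $1$.

Take an analytic primitive of $(\varrho-1)dx\wedge dy$. Its pull-back to
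$\partial\D$ is the differential of an analytic function. Subtracting the
differential of the harmonic extension of this function, we get an analytic
primitive whose pull-back to $\partial\D$ is zero. Moser's vector field
\cite{M} is then analytic and tangent to $\partial\D$, and its flow makes
$\varrho\equiv1$. Finally, the Hamiltonian flows of the functions
$(1-x^2-y^2)\cdot(\text{affine function})$ generate a group which is
transitive on the open disc. So the fixed point can be moved to $0$.
\end{proof}

\section{Proof of Theorem \ref{glue}}

Throughout this section $J_j=[j\kappa,1-j\kappa]$.

\subsection{The two-sided model.}\label{s-model}
Let $X(I)=(2I-1)/(1-10\kappa)$. It maps $J_5$ onto $[-1,1]$, and its slope is
at most $4$. For an integer $m\ge1$ put
$$P(X)=\sum_{j=0}^mX^{2j},\qquad \ell(I)=2\ln\delta-2P(X(I)),\qquad
A(I)=e^{\ell(I)/2},$$
where $0<\delta<\kappa/3$ is a small constant, independent of $m$. Put also
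$$N(I)=P(|X(I)|)\ge1,\qquad r(I)=10^{-3}N(I)^{-2}.$$
For $t\ge0$ we have $P'(t)\le\sum_{j=0}^m(2j+1)t^{2j}\le2P(t)^2$. Hence
$P\le2P(t)$ and $P'\le8P(t)^2$ on $[0,t+1/(4P(t))]$. Since the coefficients
of $P$ are nonnegative, $|I'-I|\le r(I)$ implies
\begin{equation}\label{slow}
|P(X(I'))-P(X(I))|\le\tfrac1{20},\qquad |N(I')-N(I)|\le\tfrac1{20}.
\end{equation}

On the strip $\Sigma=\{|\Im I|\le1/(24m)\}$ we have $\Re P(X)\ge N/2$. Indeed,
if $|X|\ge1/2$ then $|\arg X^{2j}|\le\pi/3$ for all $j\le m$, and if
$|X|\le1/2$ then $\Re P\ge2/3$ and $N\le4/3$. By \eqref{slow}, the open set
$$U=\{I:\Re P(X(I))>N(I)/3\}$$
contains the disc of radius $r(I)$ about each $I\in\Sigma$. On $U$,
\begin{equation}\label{amp}
|A|\le\delta e^{-N/3},\qquad |A|/r\le5000\,\delta .
\end{equation}

\begin{Lemma}\label{model}
Let $\delta$ be smaller than an absolute constant. There are holomorphic
functions $a$, $s$, $b=Ae^s$ on $U$, and holomorphic functions $F,G$ on
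$\{(I,\zeta):I\in U,\ |\zeta|<r(I)/8\}$, all commuting with complex
conjugation, with the following properties. Here $C_0$ is an absolute
constant.
\begin{enumerate}
\item $|a-I|\le|A|/4$, $|s|\le C_0|A|/r\le1/4$ and $|b|\le r/16$. On
$\Sigma$, $|a'|+2|b'|\le2$.
\item $|F|\le C_0|\zeta|$ and $|G|\le8|\zeta|/r$.
\item On the surface $\{(I,Z_+,Z_-):Z_+Z_-=b(I)^2\}$ let $K=a+Z_++Z_-$. Where
$|Z_-|<r/8$, the function $w=Z_+e^{G(I,Z_-)}$ satisfies
\begin{equation}\label{sympl}
K=I+F(I,Z_-)+w,\qquad d\ln w\wedge dK=d\ln Z_+\wedge dI .
\end{equation}
Where both $|Z_\pm|<r/8$,
\begin{equation}\label{split}
\ell(K)=\ell(I)+2s+G(I,Z_+)+G(I,Z_-).
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $a=I+Ap$, $b=Ae^s$ and $Z_\pm=bz^{\pm1}$, and expand
$$\ell\big(a+b(z+z^{-1})\big)-\ell(I)=\ell_0+\sum_{j\ge1}\ell_j(z^j+z^{-j}).$$
We determine $(p,s)$ by
\begin{equation}\label{hodo}
s=\ell_0/2,\qquad p=e^s\ell_1 .
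\end{equation}
By \eqref{slow} and the Schwarz lemma, $|\ell(I+t)-\ell(I)|\le|t|/r$ for
$|t|\le r$. So the right hand sides of \eqref{hodo} are $O(|A|/r)$ for
$|p|,|s|\le1$. By \eqref{amp} and Cauchy's estimate they define a contraction
of $\{|p|,|s|\le1/4\}$, uniformly in $I\in U$. Its fixed point is holomorphic
in $I$ and commutes with conjugation. This gives the first three bounds in
(1). If $I\in\Sigma$, then $|a(I')-I'|$ and $|b(I')|$ are at most $2|A(I)|$
for $|I'-I|\le r(I)$. Thus $|a'(I)-1|$ and $|b'(I)|$ are $O(\delta)$, and (1)
follows.

Integrating over $|z|=r/(4|b|)$, where $|K-I|\le r$, we get
$|\ell_j|\le(4|b|/r)^j$. Define
$$G(I,\zeta)=\sum_{j\ge1}\ell_j\Big(\frac\zeta b\Big)^j,\qquad
F(I,\zeta)=\zeta-\frac{b^2}{\zeta}\Big(e^{G(I,\zeta)}-1-\ell_1\frac\zeta b\Big).$$
The last bracket is $O(|\zeta|^2/r^2)$, so (2) holds. The first equation of
\eqref{hodo} gives \eqref{split}. The second says $a=I+b\ell_1$, which gives
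the first identity of \eqref{sympl}.

Write $d\ln w\wedge dK=\mathcal J(I,z)\,d\ln z\wedge dI$ for $|z|>1/2$. The
left side equals
$$d\big(\ln b+\ln z+G(I,b/z)\big)\wedge d\big(I+F(I,b/z)\big),$$
so $\mathcal J$ is holomorphic at $z=\infty$, with value $1$. The function
$K$ is invariant under $z\mapsto1/z$, and \eqref{split} says that
$w(I,z)w(I,1/z)=e^{\ell(K)}$. Hence $\mathcal J(I,1/z)=\mathcal J(I,z)$ for
$1/2<|z|<2$. Therefore $\mathcal J(I,\cdot)$ extends holomorphically to the
Riemann sphere, and $\mathcal J\equiv1$.
\end{proof}

\begin{Remark}
Equations like \eqref{hodo} are known as endpoint equations for equilibrium
measures \cite{ST}. The last step is the Riemann--Hilbert argument used for
the dispersionless Toda hierarchy \cite{TT}.
\end{Remark}

\subsection{The weight function.}
The model requires $Z_+Z_-=b^2$, whereas $\xi^q\eta^q$ vanishes to order $q$
at $I=0$. The next lemma reconciles the two. For $\lambda\ge1$ let
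$$\Pi=\Big\{|\Re I|<2R^2,\ -\frac1{4\lambda}<\Im I<2R^2\Big\},\qquad
S=\Pi\cap\Big\{\Im I<\frac1{4\lambda}\Big\}.$$

\begin{Lemma}\label{weight}
There is $C_1=C_1(\kappa,R)$ such that for all large $\lambda$ there is a
holomorphic function $\phi$ on $\Pi$ with the following properties.
\begin{enumerate}
\item $|\phi|\le C_1\lambda$ on $\Pi$, and $\Re\phi\le C_1$ on $S$.
\item $\Re\phi\le-\ln(2R)$ where $\Im I\le-1/(100\lambda)$, and also near
$I=1$.
\item $|Ie^{\phi+\phi^*}|\le1$ on $S$.
\item The function $\Theta=\ln I+\phi+\phi^*$ satisfies
$|\Theta|\le e^{-\kappa\lambda/2}$ on $S\cap\{\Re I\in J_{3/2}\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In this proof implied constants depend only on $\kappa$ and $R$. The function
$$E(z)=\frac1{2\pi}\int_0^\infty\frac{e^{izt}}{\cosh(t/2)}\,dt$$
is holomorphic for $\Im z>-1/2$ and bounded for $\Im z\ge-1/4$, and
$E+E^*=1/\cosh\pi z$. The real part of $1/\cosh\pi z$ is the Poisson kernel
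of the strip $|\Im z|<1/2$ for equal data on the two sides. Put
$B=\ln(16R^2)$, let $\gamma(t)=B-\ln|t+i/(2\lambda)|$ on $J_1$ and $\gamma=0$
elsewhere on $\R$, and define
$$\phi_0(I)=-\frac B2+\int\gamma(t)\,\lambda E(\lambda(I-t))\,dt .$$
Then $\phi_0=O(\lambda)$ on $\Pi$. The variation of $\gamma$ is $O(1)$, so
integration by parts gives $\phi_0'=O(\lambda)$ on $\Pi$. On the real axis
$2\Re\phi_0=\phi_0+\phi_0^*=O(1)$. Hence $|\Re\phi_0|\le C_2$ on $S$, with
$C_2=C_2(\kappa,R)$. Moreover $\Re\phi_0(1)\to-\ln(4R)$ as
$\lambda\to\infty$. Therefore
$$\phi=\phi_0-iL\lambda I,\qquad L=100\,(C_2+\ln(2R)),$$
satisfies (1) and (2), and $\phi+\phi^*=\phi_0+\phi_0^*$.

Consider $v=\ln|I|+\Re(\phi_0+\phi_0^*)$ on the rectangle $|\Re I|<2R^2$,
$|\Im I|<1/(2\lambda)$. It is subharmonic and bounded above. On the
horizontal sides its boundary value is $0$ over the interior of $J_1$, and
$\ln|I|-B<0$ outside $J_1$. On the vertical sides $v=\ln|I|-B+o(1)<0$. The
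maximum principle gives $v\le0$, which is (3).

Over $J_1$ the function $v$ is harmonic, is $O(1)$, and vanishes on the
horizontal sides. So $v=O(e^{-\pi\kappa\lambda/4})$ over $J_{5/4}$. Since
$\Re\Theta=v$, we get $\Theta'=O(\lambda e^{-\pi\kappa\lambda/4})$ on
$S\cap\{\Re I\in J_{3/2}\}$. As $\Theta$ is real on the real axis, (4)
follows.
\end{proof}

\subsection{Construction of the map.}\label{s-constr}
Let $\Lambda$ be a large constant, to be chosen in terms of $\kappa$ and $k$,
and set
$$\lambda=\Lambda\ln q,\qquad m=\lfloor\sqrt{\ln q}\rfloor,\qquad
\varepsilon=e^{-\kappa\lambda/2}=q^{-\kappa\Lambda/2}.$$
From now on $q$ is large in terms of $\kappa,R,k,\Lambda$. In particular
$S\subset\Sigma$. We write $O(q^{-\infty})$ for a quantity which decays
faster than every power of $q$. If $\Re I\notin J_4$ then
$N\ge(1+2\kappa)^{2m}$, so by \eqref{amp}
\begin{equation}\label{tiny}
A(I)=O(q^{-\infty})\qquad\text{for } I\in S,\ \Re I\notin J_4 .
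\end{equation}

On $D_R$ define
$$\zeta_+=A(I)\,\xi^qe^{q\phi(I)}\ \text{ if }I\in\Pi,\qquad
\zeta_+=0\ \text{ otherwise},\qquad \zeta_-=\overline{\zeta_+\circ\sigma}.$$
By Lemma \ref{weight},
\begin{equation}\label{neg}
|\zeta_\pm|\le2^{-q}\quad\text{where }\pm\Im I\le-\frac1{100\lambda},
\text{ and near }\{I=1\},
\end{equation}
\begin{equation}\label{prod}
|\zeta_+\zeta_-|\le|A(I)|^2\quad\text{where }I\in S .
\end{equation}
The discontinuities of $\zeta_\pm$ thus lie inside the set where
$|\zeta_\pm|\le2^{-q}<\varepsilon$. Consequently
$$V=\{\max(|\zeta_+|,|\zeta_-|)>\varepsilon\}$$
is open, and the sets $V_\pm=V\cap\{|\zeta_\pm|\ge|\zeta_\mp|\}$ are closed
in $V$. Let
\begin{gather*}
Q_1=\Big\{\Re I\in J_3,\ |\Im I|\le\frac1{16\lambda}\Big\},\qquad
Q_2=\Big\{\Re I\in J_2,\ |\Im I|\le\frac1{8\lambda}\Big\},\\
\Pi'=\Big\{|\Re I|\le R^2+1,\ -\frac1{7\lambda}\le\Im I\le R^2+1\Big\}.
\end{gather*}
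Choose a smooth function $\chi=\chi^*:\C\to[0,1]$, equal to $1$ on $Q_1$ and
supported in $Q_2$, whose derivatives of order $j$ are $O(\lambda^j)$. For
$I$ near $Q_2$ put
$$\nu=s-\frac q2\,\Theta,\qquad Z_\pm=e^\nu\zeta_\pm .$$
Then $|\nu|\le1$ and $Z_+Z_-=b^2$. On $V_+$ we have $|Z_-|\le|b|\le r/16$.

Next, let $\chi_1$ be smooth, compactly supported in $\Pi$, and equal to $1$
on $\Pi'$. For a polynomial $\phi_1$, define on $\C$
$$\theta=\chi_1\phi+(1-\chi_1)\phi_1-\tfrac12\chi\Theta .$$
Then $\bar\partial\theta=(\phi-\phi_1)\bar\partial\chi_1-\frac12\Theta\,
\bar\partial\chi$, where $\bar\partial=\partial/\partial\bar I$. By Runge's
theorem and Lemma \ref{weight}(4), we can choose $\phi_1$ so that
\begin{equation}\label{dbar}
\operatorname{supp}\bar\partial\theta\subset\Pi,\qquad
\|\bar\partial\theta\|_{C^k}\le q\varepsilon .
\end{equation}
No bound on $\phi_1$ will be needed.

On a neighborhood of $V_+$ define
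\begin{gather*}
\Gamma=\chi(I)\big(\nu+G(I,Z_-)\big),\qquad w=\zeta_+e^\Gamma,\\
\hat I=I+\chi(I)F(I,Z_-),\qquad K=\hat I+w,
\end{gather*}
where the terms containing $\chi$ are zero for $I\notin Q_2$. Let
$h_+=(\xi',K/\xi')$, with
\begin{equation}\label{xi}
\xi'=\xi\exp\Big(\phi(I)-\theta(K)+\frac{2\Gamma+\ell(I)-\ell(K)}{2q}\Big).
\end{equation}
Note that
\begin{equation}\label{wq}
w=A(K)\,(\xi')^qe^{q\theta(K)} .
\end{equation}
On a neighborhood of $V_-$ let $h_-=\sigma h_+\sigma$. Both maps commute with
$R_{1/q}$.

\begin{Lemma}
We have $h_+=h_-$ near $V_+\cap V_-$.
\end{Lemma}

\begin{proof}
At a point of $V_+\cap V_-$ we have $|\zeta_+|=|\zeta_-|>\varepsilon$. By
\eqref{neg}, \eqref{prod} and \eqref{tiny}, $|\Im I|<1/(100\lambda)$ and
$\Re I\in J_4$. So $\chi(I)=1$ nearby, and \eqref{sympl} gives
$$I\circ h_+=I\circ h_-=K=a+Z_++Z_- .$$
At the point itself, $K=a(I)+2b(I)\cos t$ for some real $t$. By Lemma
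\ref{model}(1), $|K-I|\le3\delta<\kappa$ and $|\Im K|\le2|\Im I|$. Thus $K$
is interior to $Q_1$, where $\theta+\theta^*=\phi+\phi^*-\Theta=-\ln$.

Let $\eta'$ be the second component of $h_-$. Near the point, \eqref{xi}
gives
$$\xi'\eta'=K\exp\Big(\Theta(I)+\frac{2\nu+G(I,Z_-)+G(I,Z_+)+\ell(I)-\ell(K)}
q\Big).$$
The exponent vanishes by \eqref{split} and the definition of $\nu$. Hence
$\xi'\eta'=K$, which means $h_+=h_-$.
\end{proof}

So $h_+$ and $h_-$ define a smooth map $h_0$ on $V$. Take a smooth function
$\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on
$[3,\infty)$, and set
$$\tau=1-\chi_0(|\zeta_+|/\varepsilon)\,\chi_0(|\zeta_-|/\varepsilon),\qquad
h=\id+\tau\,(h_0-\id).$$
The function $\tau$ is smooth and supported in $V$. So $h$ is smooth on
$D_R$, and it commutes with $\sigma$ and $R_{1/q}$. It is the identity near
$0$, and near $\{I=1\}$ by \eqref{neg}. At real points $|\zeta_+|=|\zeta_-|$,
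so by \eqref{prod} and \eqref{tiny} it is the identity at the real points
with $I\ge1$. Thus $h$ is admissible.

\subsection{Estimates.}\label{s-est}
By symmetry it is enough to work on $V_+$. Below, derivatives are of order at
most $k+1$, and \emph{the exponent in $q^{O(1)}$ depends only on $k$}.

\smallskip
\noindent\textbf{Step 1. Polynomial bounds.}
Since $m=o(\ln q)$, the function $\ell$ and its derivatives are at most $q$
on any fixed bounded set, and $r\ge16/q$ there. By Cauchy's estimate, the
derivatives of $\phi$ on $\Pi'$, and of $a$ and $\nu$ on $Q_2$, are bounded
by powers of $\lambda$. Those of $\Theta$ on $Q_2$ are at most
$q\varepsilon$.

Where $|\zeta_+|>\varepsilon$ we have $I\in\Pi'$ and $1/|\xi|=O(\lambda)$.
Indeed, if $|I|\ge1/(4\lambda)$ we use $|\xi|\ge|I|/R$. Otherwise $I\in S$,
and $2^{-q}<|\zeta_+|\le|\xi|^qe^{C_1q}$. Where $I\in Q_2$ we have
$|\xi|,|\eta|\ge\kappa/R$. Hence
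\begin{equation}\label{logder}
|\partial^j\zeta_\pm|\le q^{O(1)}|\zeta_\pm|\qquad
\text{where }|\zeta_\pm|>\varepsilon\text{ or }I\in Q_2 .
\end{equation}
In particular the derivatives of $\tau$ are at most $q^{O(1)}$.

The functions $F/\zeta$ and $G/\zeta$ are holomorphic and $O(q)$ on
$S\times\{|\zeta|<2/q\}$. So, where $I\in Q_2$ and $|Z_-|\le1/q$,
\begin{equation}\label{FG}
|\partial^j(F(I,Z_-))|+|\partial^j(G(I,Z_-))|\le q^{O(1)}|Z_-| .
\end{equation}

Let $T=Q_2\setminus\operatorname{int}Q_1$. At the points of $V_+$ with
$I\in T$,
\begin{equation}\label{Zsmall}
Z_-=O(q^{-\infty}).
\end{equation}
If $\Re I\notin J_4$ this follows from $|Z_-|\le|b|$ and \eqref{tiny}. If
$\Im I\ge1/(16\lambda)$ it follows from \eqref{neg}. The remaining case
$\Im I\le-1/(16\lambda)$ does not occur on $V_+$.

We have $K=I+\zeta_+$ for $I\notin Q_2$, and $K=a+Z_++Z_-$ for $I\in Q_1$.
For $I\in T$ we use \eqref{FG} and \eqref{Zsmall}. In all cases,
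\begin{equation}\label{Kder}
|\partial^jK|\le q^{O(1)}(1+|\zeta_+|)\qquad\text{on }V_+ .
\end{equation}

\smallskip
\noindent\textbf{Step 2. The form $h_+^*\Omega$.}
By \eqref{wq} and $K=\hat I+w$,
$$h_+^*\Omega=d\ln\xi'\wedge dK=\frac1q\,d\ln w\wedge d\hat I
-\bar\partial\theta(K)\,d\bar K\wedge dK .$$
The last term is supported where $K\in\Pi$. There $w=K-\hat I$ is bounded,
and so is $\zeta_+$. By \eqref{dbar} and \eqref{Kder}, this term has $C^k$
norm at most $q^{O(1)}\varepsilon$.

The first term is exactly $\Omega$ for $I\notin Q_2$. By \eqref{sympl} the
same is true for $I\in Q_1$. For $I\in T$ it equals
$$\Big(\frac{d\xi}\xi+d\phi+\frac{d\ell}{2q}+\frac{d(\chi\nu)}q
+\frac{d(\chi G)}q\Big)\wedge\big(dI+d(\chi F)\big).$$
By \eqref{FG} and \eqref{Zsmall}, this is
$\Omega+q^{-1}\nu\,d\chi\wedge dI+O(q^{-\infty})$ in $C^k$. Since powers of
$\lambda$ are $o(q^{1/2})$, we obtain
\begin{equation}\label{form}
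\|h_+^*\Omega-\Omega\|_{C^k(V_+)}\le q^{-1/2}+q^{O(1)}\varepsilon .
\end{equation}

\smallskip
\noindent\textbf{Step 3. The cut-off.}
Consider a point of $V_+$ near which $\tau\not\equiv1$. There
$|\zeta_\pm|\le3\varepsilon$. If $I\in Q_2$, then $|Z_\pm|$, $|b|$ and $|A|$
are $O(\varepsilon)$. By \eqref{slow} and Lemma \ref{model}(1),
$s=O(q\varepsilon)$ on the disc of radius $1/q$ about $I$. Using
\eqref{logder} and \eqref{FG}, we see that $\Gamma$, $K-I$ and their
derivatives are at most $q^{O(1)}\varepsilon$. This also holds if
$I\notin Q_2$.

For $\Lambda$ large the segment $[I,K]$ lies in $\Pi'$, so
$$\phi(I)-\theta(K)=\phi(I)-\phi(K)+\tfrac12(\chi\Theta)(K).$$
It now follows from \eqref{xi} that $h_+-\id$ and its derivatives are at most
$q^{O(1)}\varepsilon$ at this point. By Step 1, the same is true of $h-\id$.

We fix $\Lambda$ so large that all the terms
$q^{O(1)}\varepsilon=q^{O(1)-\kappa\Lambda/2}$ above are at most $1/q$.
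Together with \eqref{form}, this proves (1) of Theorem \ref{glue}. By Lemma
\ref{weight}(1), $|\zeta_+|\le e^qR^qe^{C_1\Lambda q\ln q}$. So \eqref{Kder}
proves (2).

\smallskip
\noindent\textbf{Step 4. The real disc.}
On $J_6$ we have $P(X)\le1/(1-X^2)$. Hence $r_0\le b\le1$ and $|a-I|\le b$
there, with $r_0>0$ depending only on $\kappa$. At real points with
$I\in J_6$ we therefore have $\tau=1$ and
$$I\circ h=a(I)+2b(I)\cos\big(q\arg\xi+q\Im\phi(I)\big).$$
Under $\mu$, the variables $I$ and $\arg\xi$ are independent and uniform.
Given $I\in J_6$, the law of $I\circ h$ is the arcsine law on $[a-2b,a+2b]$.
Its density is at least $1/(2\pi)$ on $[I-r_0,I+r_0]$. Thus
$$2\pi\int_\D|u\circ I-v\circ I\circ h|^2d\mu\ \ge\
W:=\int_{J_6}\int_{I-r_0}^{I+r_0}|u(I)-v(t)|^2\,dt\,dI .$$
If $|I-I'|\le r_0$, the two ranges of $t$ share an interval of length $r_0$.
Averaging $|u(I)-u(I')|^2\le2|u(I)-v(t)|^2+2|u(I')-v(t)|^2$ over it gives
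$$\iint_{I,I'\in J_6,\ |I-I'|\le r_0}|u(I)-u(I')|^2\,dI\,dI'\le8W .$$
Cut $J_6$ into a fixed number of equal intervals of length at most $r_0/2$.
The left side controls the variance of $u$ on each of them, and the squared
differences of its means on adjacent ones. This proves (3). \qed

\section{Proof of Theorem \ref{main}}

\subsection{The inductive scheme.}\label{s-scheme}
We construct admissible local diffeomorphisms $H_n$, defined near
$\overline{D_4}$, and smooth maps $f_n:\overline{D_2}\to D_3$ commuting with
$\sigma$, such that
$$H_nf_n=R_\alpha H_n .$$
We start with $H_0=\id$ and $f_0=R_\alpha$, and write $\Omega_n=H_n^*\Omega$,
so that $f_n^*\Omega_n=\Omega_n$. On $\D$ the map $H_n$ is a diffeomorphism
and $f_n=H_n^{-1}R_\alpha H_n$.

Fix a sequence $(\kappa_n)$ in $\{1/j:j\ge20\}$ which takes each value
infinitely often. Given $H_n$ and $f_n$, choose $R\ge5$ with
$H_n(\overline{D_4})\subset D_{R-1}$. Apply Theorem \ref{glue} with this $R$,
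$\kappa=\kappa_n$ and $k=n+2$. By \eqref{arith} there are convergents $p/q$
with $q$ arbitrarily large and
\begin{equation}\label{close}
|\alpha-p/q|\le e^{-(C+1)q\ln q}.
\end{equation}
Let $h_n=h$ be the corresponding map. For $q$ large, $\Re h^*\Omega$ is
nondegenerate, so $h$ is a local diffeomorphism.

Let $Y$ be the pull-back by $h$ of the real vector field generating $R_t$. It
satisfies
$$\iota_Y\,h^*\Omega=2\pi i\,d(I\circ h).$$
Taking real parts and using (1) and (2) of Theorem \ref{glue}, we get
$\|Y\|_{C^k}=O(e^{Cq\ln q})$. By \eqref{close}, the map
$$g=R_{p/q}\circ\exp\big((\alpha-p/q)Y\big)$$
is defined on $D_{R-1}$, and tends to $R_\alpha$ in $C^{n+1}$ as
$q\to\infty$. It commutes with $\sigma$. Since $h$ commutes with $R_{p/q}$,
we have $hg=R_\alpha h$.

Put $H_{n+1}=hH_n$. The map $H_n$ is a local diffeomorphism, and $gH_n$ is
close to $H_nf_n$. So there is a unique $f_{n+1}$ close to $f_n$ with
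\begin{equation}\label{lift}
H_nf_{n+1}=gH_n .
\end{equation}
It commutes with $\sigma$ by uniqueness, and
$H_{n+1}f_{n+1}=R_\alpha H_{n+1}$. As $q\to\infty$, both $f_{n+1}-f_n$ and
$$\Omega_{n+1}-\Omega_n=H_n^*(h^*\Omega-\Omega)$$
tend to $0$ in $C^{n+1}$.

Taking $q$ large at each step, we obtain $C^\infty$ limits
$f=\lim f_n:\overline{D_2}\to D_3$ and $\Omega'=\lim\Omega_n$, with all the
$\Omega_n$ uniformly close to $\Omega$. We can also arrange that \emph{$f$
satisfies any finite list of $C^1$-open conditions which hold for $f_n$},
this list being chosen after step $n$.

Each $\Omega_n$ is closed, has square zero, satisfies
$\sigma^*\Omega_n=-\overline{\Omega_n}$, and equals $\Omega$ near $\{I=1\}$.
So Lemma \ref{straight} applies, and $\Psi f\Psi^{-1}$ is an analytic area
preserving diffeomorphism of $\D$.

On $\D$, each $f_n$ equals $R_\alpha$ near $0$. Thus $f(0)=0$ and
$Df(0)=R_\alpha$. For $1\le j\le n$, the origin is the only fixed point of
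$f_n^j$ in $\D$, and it is nondegenerate. This is a $C^1$-open condition among
maps of $\D$ fixing $0$, and we impose it on $f$. Hence $\Psi f\Psi^{-1}$ is
an analytic pseudo-rotation with rotation number $\alpha$.

\subsection{Ergodicity.}
Let $\mathcal E$ be averaging over the circles centered at $0$, and let
$\|\cdot\|$ be the norm of $L^2(\mu)$. Fix a dense sequence $(\varphi_j)$ in
$C(\D,\R)$. For a member $\varphi$ of this sequence, put
$$u_n=\mathcal E(\varphi\circ H_n^{-1}).$$
This is a function of $I$.

Consider step $n$. The average of $\varphi\circ H_n^{-1}$ over the group
generated by $R_{1/q}$ tends uniformly to $u_n$ as $q\to\infty$. Since $h_n$
commutes with this group,
$$u_{n+1}=\mathcal E(u_n\circ h_n^{-1})+o(1)$$
uniformly. Now $\mathcal E$ is an orthogonal projection, and the Jacobian of
$h_n|_\D$ tends uniformly to $1$. Therefore
$$\|u_n-u_{n+1}\circ h_n\|^2=\|u_n\|^2-\|u_{n+1}\|^2+o(1).$$
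We take $q$ so large that the error is at most $2^{-n}$ for
$\varphi_1,\dots,\varphi_n$. The sum then telescopes, and
$\sum_n\|u_n-u_{n+1}\circ h_n\|^2<\infty$.

Apply Theorem \ref{glue}(3) along the indices with $\kappa_n=\kappa$. It
gives
$$\liminf_{n\to\infty}\ \inf_{t\in\R}\|u_n-t\|^2\le48\,\kappa\sup|\varphi|^2 .$$
As $\kappa$ is arbitrarily small, this lower limit is zero.

Since $\alpha$ is irrational, there is $T_n\ge n$ such that
$$\sup_\D\Big|\frac1{T_n}\sum_{j<T_n}\varphi\circ f_n^j-u_n\circ H_n\Big|<2^{-n}
\qquad\text{for }\varphi=\varphi_1,\dots,\varphi_n .$$
We impose this open condition on $f$. Let $\mu'$ be the $f$-invariant
probability measure on $\D$ defined by $\Omega'$. The measures $\mu'$ and
$H_n^*\mu$ are comparable, uniformly in $n$. So, along a subsequence of
times, the distance in $L^2(\mu')$ from the Birkhoff averages of $\varphi$ to
the constants tends to zero. By von Neumann's ergodic theorem these averages
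converge, and their limit must be constant. Thus $(f,\mu')$ is ergodic, and
so is $(\Psi f\Psi^{-1},\mu)$. \qed

\section{Proof of Theorem \ref{cremer}}

Here the two shears will have disjoint supports, so we need neither the
two-sided model nor a parameter $\lambda$ growing with $q$. Let
$z_\rho=(e^{3\rho},e^{-3\rho})/\sqrt2$. Note that $z_0$ is a real point with
$I=1/2$.

\begin{Lemma}\label{onesided}
Let $R\ge5$, $k\ge1$ and $0<\rho<1/10$. There are $C>0$ and, for every large
$q$, an admissible map $h:D_R\to\C^2$ commuting with $R_{1/q}$ such that:
\begin{enumerate}
\item $\|h^*\Omega-\Omega\|_{C^k}\to0$ as $q\to\infty$, and
$\|I\circ h\|_{C^{k+1}}\le e^{Cq}$;
\item $h$ is the identity at all real points;
\item $R_\alpha^j\,h(z_\rho)\notin h(D_R)$ for some $j\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a large $\lambda$ with $e^{-\kappa\lambda/2}<\rho$, where $\kappa=1/20$.
Take the function of Lemma \ref{weight}, subtract $\rho$ from it, and call
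the result $\phi$. Carry out the construction of \S\ref{s-constr} with this
$\phi$ and with
$$A\equiv1,\qquad \ell\equiv0,\qquad \chi\equiv0,\qquad
\varepsilon=e^{-\sqrt q}.$$
Then $\Gamma=0$, $w=\zeta_+$ and $K=I+\zeta_+$ on $V_+$. Over $S$ we have
$|\zeta_+\zeta_-|\le e^{-2\rho q}<\varepsilon^2$. Hence
$V_+\cap V_-=\emptyset$, and $V$ contains no real point. So $h$ is well
defined and admissible, and it satisfies (2).

The bounds \eqref{neg}, \eqref{dbar}, \eqref{logder} and \eqref{Kder} hold as
before. Steps 2 and 3 of \S\ref{s-est}, with the terms containing $\chi$
deleted, give $\|h^*\Omega-\Omega\|_{C^k}\le q^{O(1)}\varepsilon$. Since
$\lambda$ is fixed, $|\zeta_\pm|\le e^{O(q)}$. This proves (1).

By Lemma \ref{weight}(4), $|\zeta_+(z_\rho)|\ge e^{\rho q}$. So
$K_0=I(h(z_\rho))$ tends to infinity with $q$. Suppose that
$h(z)=R_t\,h(z_\rho)$ for some $z\in D_R$. Then $I(h(z))=K_0$, so
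$\tau(z)=1$, and $z$ lies in $V_+$ or $V_-$. If $z\in V_\pm$, then
\eqref{wq} and its mirror image give
$$\zeta_\pm(z)=e^{\pm2\pi iqt}w_\pm,$$
where $w_\pm$ depend only on $h(z_\rho)$. Also
$|K_0-\zeta_\pm(z)|=|I(z)|\le R^2$. This confines $qt$ modulo $1$ to two arcs
of length $O(R^2/|K_0|)$. The sequence $qj\alpha$ is dense modulo $1$, so (3)
follows.
\end{proof}

We now run the scheme of \S\ref{s-scheme} with Lemma \ref{onesided} in place
of Theorem \ref{glue}. Condition \eqref{close} becomes
$|\alpha-p/q|\le e^{-(C+1)q}$, which holds for infinitely many convergents by
hypothesis. All the $H_n$ are the identity on the real plane, so $f=R_\alpha$
on $\D$. Thus $\Psi f\Psi^{-1}$ is an analytic pseudo-rotation which is
$C^\infty$ conjugate to $R_\alpha$.

At step $n$, the map $H_n$ is a local diffeomorphism fixing $z_0$. Choose
$\rho$ so small that $z_\rho=H_n(y_n)$ for some $y_n\in D_{3/2}$ with
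$|y_n-z_0|<2^{-n}$. If the orbit of $y_n$ under $f_{n+1}$ stayed in
$\overline{D_{3/2}}$, then \eqref{lift} would give
$$R_\alpha^j\,h(z_\rho)=h\big(H_nf_{n+1}^j(y_n)\big)\in h(D_R)$$
for all $j\ge0$, contrary to Lemma \ref{onesided}(3). So this orbit leaves
$\overline{D_{3/2}}$. This is an open condition, and we impose it on $f$.

Suppose that $\Psi f\Psi^{-1}$ is analytically conjugate to $R_\alpha$ on the
open disc. Near the invariant circle through $z_0$, the conjugacy extends
biholomorphically for the complex structure of Lemma \ref{straight}. Since
$R_\alpha$ is an isometry of $\C^2$, this circle then has arbitrarily small
$f$-invariant neighborhoods in $D_2$. This contradicts the escape of the
points $y_n\to z_0$. \qed

\end{document}
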